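\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[mathscr]{eucal}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Rem}[equation]{Remark}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\KK}{\mathsf{KK}}
\newcommand{\Boot}{\mathsf{Boot}}
\newcommand{\Rep}{\mathrm{R}}
\newcommand{\SL}{\mathrm{SL}}
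\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title{Kasparov's representation ring for Kazhdan Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kasparov's ring $\Rep(G)=\KK^G(\bbC,\bbC)$, the base ring for the tensor triangular geometry of equivariant KK-theory, when $G$ is a semisimple Lie group with property~(T).
For $\SL_3(\bbR)$ and $\SL_3(\bbC)$ we prove that $\Rep(G)\cong\Rep(K)\times\bbZ$, where $K$ is a maximal compact subgroup, and we compute the Balmer spectrum of the thick subcategory generated by the unit.
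For every connected semisimple Lie group with finite centre we determine $\Rep(G)$ up to a nilpotent ideal.
This ideal can be large: for $\Sp(n,1)$ with $n\geq3$ it has infinite rank, and the ring is not noetherian.
Our proofs let the pseudodifferential operators on~$G$ act on Fredholm representations. They require excision for extensions without an equivariant section, which is established in an Appendix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Kasparov's ring and tt-geometry}
Let $G$ be a second countable locally compact group. The equivariant Kasparov category $\KK^G$ is tensor triangulated \cite{MN06}, and the endomorphism ring of its unit is \emph{Kasparov's representation ring}
\[
\Rep(G)=\KK^G(\bbC,\bbC).
\]
Its elements are the homotopy classes of \emph{Fredholm representations}: pairs of unitary representations, with a Fredholm operator which intertwines them up to compact operators. This ring acts on the whole category, and Balmer's comparison map \cite{Bal10} sends the spectrum of any tt-subcategory of $\KK^G$ to $\Spec\Rep(G)$. For compact~$G$ it is the character ring.

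Dell'Ambrogio \cite{Del10} proposed to approach the Baum--Connes conjecture by comparing the spectrum of $\KK^G$ with those of the compact subgroups of~$G$. For finite groups, Dell'Ambrogio and Martos \cite{DM24} conjectured that the cell algebras are stratified by $\Spec\Rep(G)$, and proved this rationally and in special cases. Their conjectures now follow from \cite{BD26} together with \cite{BCHNP}. The programme is aimed at non-compact groups, however, and there even the ring $\Rep(G)$ is poorly understood, as is pointed out in \cite[\S3]{DM24}.

\subsection*{Property (T)}
Let $G$ be a connected Lie group with maximal compact subgroup~$K$. Kasparov \cite{Kas88} constructed an idempotent $\gamma\in\Rep(G)$ which gives a splitting
\[
\Rep(G)\cong\Rep(K)\times(1-\gamma)\Rep(G).
\]
The second factor is invisible to compact subgroups, and it is the obstruction to the Dirac--dual Dirac method. It vanishes for amenable groups, for $\mathrm{SO}_0(n,1)$ \cite{Kas84} and for $\mathrm{SU}(n,1)$ \cite{JK95}. Up to local isomorphism, all other non-compact simple Lie groups have property~(T), and then it is nonzero.

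For these groups there are explicit models of~$\gamma$, such as Yuncken's for $\SL_3(\bbC)$ \cite{Yun11}, and Puschnigg has determined the finitely summable cycles in higher rank \cite{Pus11}. We know of no published computation of $\Rep(G)$, or of its spectrum, for a non-compact group with property~(T).

\subsection*{Results for $\SL_3$}
Our main result is a complete computation.

\begin{Thm}[see Theorem~\ref{Thm:SL3}]\label{Thm:A}
Let $G$ be $\SL_3(\bbR)$ or $\SL_3(\bbC)$. Restriction to~$K$ and the index on $G$-invariant vectors define a ring isomorphism
\[
\Rep(G)\overset{\sim}{\longrightarrow}\Rep(K)\times\bbZ .
\]
Thus $\Rep(\SL_3(\bbR))\cong\bbZ[x]\times\bbZ$ and $\Rep(\SL_3(\bbC))\cong\bbZ[x,y]\times\bbZ$.
\end{Thm}

In particular, every Fredholm representation without invariant vectors, tempered or not, is determined by its restriction to~$K$. We prove the theorem with coefficients, and this gives a description of the thick subcategory $\cat K^G$ and the localizing subcategory $\cat T^G$ of $\KK^G$ generated by the unit. Write $\Boot=\cat T^{\{1\}}$ for the bootstrap category.

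\begin{Cor}\label{Cor:tt}
For the same groups there is a tt-equivalence $\cat T^G\simeq\cat T^K\times\Boot$, and the comparison map is a homeomorphism
\[
\Spc(\cat K^G)\cong\Spec\Rep(G)=\Spec\Rep(K)\sqcup\Spec\bbZ .
\]
A localizing subcategory of $\cat T^G$ is the same as a localizing subcategory of $\cat T^K$ together with a subset of $\Spec\bbZ$.
\end{Cor}

So the compact subgroups miss exactly one copy of $\Spec\bbZ$ in this spectrum.

\subsection*{Results for all semisimple groups}
Let $G$ be a connected semisimple Lie group with finite centre, and let $G_1,\ldots,G_r$ be its non-compact simple factors with property~(T). For $J\subseteq\{1,\ldots,r\}$ let $N_J$ be the product of the $G_i$ with $i\in J$, and let $K_J$ be a maximal compact subgroup of $G/N_J$. Taking $N_J$-invariant vectors and restricting to~$K_J$ defines a map $\Phi_J\colon\Rep(G)\to\Rep(K_J)$.

\begin{Thm}[see Section~\ref{sec:spec}]\label{Thm:B}
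The map $\Phi=(\Phi_J)_J\colon\Rep(G)\to\prod_J\Rep(K_J)$ is a surjective ring homomorphism whose kernel is a nilpotent ideal. Hence
\[
\Spec\Rep(G)\cong\coprod_{J\subseteq\{1,\ldots,r\}}\Spec\Rep(K_J)
\]
is a noetherian space with exactly $2^r$ connected components.
\end{Thm}

The kernel of $\Phi$ does not vanish in general.

\begin{Thm}[see Section~\ref{sec:nil}]\label{Thm:C}
Let $G$ be $\Sp(n,1)$ with $n\geq3$, or $F_{4(-20)}$. The nilradical of $\Rep(G)$ is an abelian group of infinite rank, and $\Rep(G)$ is not noetherian.
\end{Thm}

\subsection*{Pseudodifferential operators}
For a discrete group, $\Rep(G)$ is the K-homology of the full group C*-algebra. For a Lie group there is only a map
\[
j\colon\Rep(G)\longrightarrow\KK(C^*G,\bbC),
\]
which is zero for $G=\bbR$. Its target is accessible through the unitary dual. To control its kernel, we observe that every Fredholm representation is a cycle over the middle term of the pseudodifferential extension
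\[
0\longrightarrow C^*G\longrightarrow\Psi\longrightarrow C(\bbS)\longrightarrow0 ,
\]
where $\bbS$ is the sphere of $\fg^*$ with the coadjoint action. For $\SL_3$ all stabilizers on $\bbS$ have $\gamma=1$, which suggests that $j$ is injective on $(1-\gamma)\Rep(G)$. For other groups it suggests an induction over the stabilizers.

The difficulty is that this extension comes with no equivariant completely positive section, so the exact sequences of $\KK^G$ do not apply to it. In Appendix~\ref{sec:app} we recover them over amenable spaces, and in general after multiplying by suitable elements of $\Rep(G)$. For $\SL_3$ the action on $\bbS$ is not amenable. Near the non-amenable orbits we use parabolic induction to lift a subalgebra of symbols to honest commuting operators.

The use of operators along the orbits comes from transversal index theory, see \cite{Kas16}. The Appendix combines Arveson's patching of sections \cite{Arv77} with the stabilization by $L^2G$ used in \cite{BS89,Mey00,Tho00}; see also \cite{FGT24} on asymptotically equivariant sections.

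\begin{Rem}
For general~$G$ we do not compute the nilradical of $\Rep(G)$ or the Balmer spectrum of $\cat K^G$. Our results do not settle any case of the Baum--Connes conjecture with coefficients, since they do not say how $1-\gamma$ acts on reduced crossed products.
\end{Rem}

\section{Preliminaries on equivariant KK-theory}

We refer to \cite{Kas88,MN06} for the category $\KK^G$. A \emph{reductive} group will mean a Lie group in Harish-Chandra's class, as in \cite[Ch.\,VII]{Kna02}. This class contains the connected semisimple groups with finite centre. It is closed under passing to Levi subgroups of parabolic subgroups and to centralizers of elliptic elements of the Lie algebra. We write $C^*G$ for the full group C*-algebra, $\widehat G$ for the unitary dual, and $(C^*G)_\Omega$ for the ideal of an open subset $\Omega\subseteq\widehat G$.

\subsection{Annihilators}
For $A\in\KK^G$ let $\Ann(A)=\{x\in\Rep(G)\mid x\cdot\id_A=0\}$. A distinguished triangle $A\to B\to C\to\Sigma A$ gives
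\begin{equation}\label{eq:ann}
\Ann(A)\Ann(C)\subseteq\Ann(B).
\end{equation}
If $x$ restricts to zero on a closed subgroup~$H$, then by the projection formula $x$ annihilates every algebra induced from~$H$. This applies to $C_0(Y)$ for any $G$-space~$Y$ with a continuous equivariant map to $G/H$.

\begin{Lem}\label{Lem:contract}
Let $H=L\ltimes V$. If the identity of~$H$ is homotopic through endomorphisms to the projection onto~$L$, then restriction $\Rep(H)\to\Rep(L)$ is bijective. This holds for $H=L\times\bbR^d$, and for a parabolic subgroup $H$ of a reductive group with Levi subgroup~$L$.
\end{Lem}

\begin{proof}
Pulling a cycle back along a homotopy of endomorphisms gives a homotopy of cycles. In the first example, rescale~$\bbR^d$. In the second, conjugate by a central one-parameter subgroup of~$L$ which contracts the unipotent radical.
\end{proof}

\subsection{The element $\gamma$}

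\begin{Rec}\label{Rec:gamma}
Let $G$ be a Lie group with finitely many components. Parts (a) and~(b) are in \cite[\S5]{Kas88}.
\begin{enumerate}[(a)]
\item The idempotent $\gamma=\gamma_G$ factors through an algebra induced from~$K$. It restricts to $1\in\Rep(K)$, and restriction $\gamma\KK^G(A,B)\to\KK^K(A,B)$ is bijective. For reductive~$G$ it is represented on the $L^2$-forms on~$G/K$.
\item If $f\colon H\to G$ is a homomorphism of such groups with amenable kernel and closed image, then $f^*\gamma_G=\gamma_H$.
\item If $G$ has the Haagerup property, then $\gamma=1$ \cite{HK01}. This covers amenable groups, and the groups of Theorem~\ref{Thm:B} with $r=0$.
\item If $U$ is an invariant open subset of an amenable compact metrizable $G$-space, then $1-\gamma\in\Ann(C_0(U))$ \cite{Tu99}.
\end{enumerate}
\end{Rec}

\begin{Def}
An element of $\Rep(G)$ is \emph{regular} if it has a cycle whose representation is contained in a multiple of~$L^2G$. By Fell absorption the regular elements form an ideal $\fr=\fr_G$. Restriction to closed subgroups preserves regularity.
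\end{Def}

\subsection{From representations to K-homology}\label{subsec:j}
Let $G$ be reductive, let $T$ be a compact torus (often trivial), and let $B$ carry the trivial action. Let $(\cat E,U,F)$ be a cycle for $x\in\KK^{G\times T}(\bbC,B)$. Letting $C^*G$ act on $\cat E$ through~$U$, we obtain two classes
\[
j(x)\in\KK^T(C^*G,B)\qquad\textrm{and}\qquad x^\flat\in\KK^{G\times T}(C^*G,B),
\]
where in the second one $G$ acts on $C^*G$ by conjugation. This action is inner, so $x^\flat$ is the composite of $j(x)$ with a Morita equivalence. Therefore
\begin{equation}\label{eq:flat}
j(x)=0\quad\Longrightarrow\quad x^\flat=0 .
\end{equation}
The class $j(x)$ is the descent $x\rtimes G$ followed by the trivial representation of~$G$. Since descent is a functor,
\begin{equation}\label{eq:j}
j(zx)=j(x)\circ(z\rtimes G)\qquad(z\in\Rep(G)).
\end{equation}

\begin{Lem}\label{Lem:CK}
Let $\lambda\colon C^*G\to C^*_rG$ be the regular representation. In $\KK$, the inclusion of $\ker\lambda$ identifies it with the image of the idempotent $(1-\gamma)\rtimes G$. In particular $\lambda\circ((1-\gamma)\rtimes G)=0$.
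\end{Lem}

\begin{proof}
By the Connes--Kasparov isomorphism \cite{CEN03}, the idempotent $(1-\gamma)\rtimes_rG$ is zero on $K_*(C^*_rG)$. The algebra $C^*_rG$ is of type~I, so by the universal coefficient theorem this idempotent has square zero, and hence vanishes. On the other hand $\lambda$ is invertible on the summands cut out by~$\gamma$, because $\gamma$ factors through an algebra induced from~$K$. Thus $\lambda$ is the projection onto the image of $\gamma\rtimes G$. Its fibre is $\ker\lambda$, since $C^*_rG$ is nuclear.
\end{proof}

\subsection{Excision}
The following substitute for exactness is proved in Appendix~\ref{sec:app}.

\begin{Prop}\label{Prop:exc}
Let $G$ be reductive and let $0\to I\to A\to C_0(U)\to0$ be an extension of separable $G$-C*-algebras.
\begin{enumerate}[\rm(a)]
\item If $U$ is an invariant open subset of an amenable compact metrizable $G$-space, then $1-\gamma$ annihilates $\cone(I\to A)$. Hence $I\to A$ induces a bijection on $(1-\gamma)\KK^G(\bbC,-)$.
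\item For any~$U$, the ideal $\fr\cdot\Ann(C_0(U))$ annihilates $\cone(I\to A)$.
\end{enumerate}
\end{Prop}

\section{Fredholm representations and pseudodifferential operators}

Let $G$ be reductive, and let $\bbS=(\fg^*\smallsetminus0)/\bbR_{>0}$. We fix a Euclidean norm on $\fg^*$ and represent points of $\bbS$ by unit vectors.

\begin{Rec}[see \cite{Vas06}]
By a \emph{pseudodifferential operator} we mean a compactly supported distribution on~$G$ which is smooth away from the identity~$e$ and has a classical conormal singularity at~$e$. These are closed under convolution and adjoints, and the principal symbol is multiplicative. They include the enveloping algebra, where $X\in\fg$ has symbol $\xi\mapsto i\xi(X)$. Operators of negative order are $L^1$-functions, and those of order zero are multipliers of~$C^*G$. The closure $\Psi$ of the latter in $M(C^*G)$ is a separable unital C*-algebra, and the symbol gives an extension
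\begin{equation}\label{eq:psi}
0\longrightarrow C^*G\overset{\iota}{\longrightarrow}\Psi\longrightarrow C(\bbS)\longrightarrow0 .
\end{equation}
The group acts on $\Psi$ by conjugation, inducing the coadjoint action on~$\bbS$. The action is norm continuous, because the commutator of $X\in\fg$ with an operator of order zero has order zero. We write $[1]\in\KK^G(\bbC,\Psi)$ for the unit.
\end{Rec}

\begin{Lem}\label{Lem:comm}
Let $U$ be a unitary representation of~$G$ on a Hilbert module~$\cat E$ over an algebra with trivial action, and let $\cat V$ be a closed $G$-invariant space of operators on~$\cat E$. Let $F$ be an operator such that $g\mapsto g(F)-F$ is norm continuous with values in~$\cat V$. Then for $D\in\Psi$ the commutator $[U(D),F]$ lies in the closed span of $\cat V\cdot U(C^*G)$.
\end{Lem}

\begin{proof}
By approximation we may assume that $D$ is a pseudodifferential operator of order zero and that $g\mapsto g(F)$ is smooth. By Taylor's formula and a partition of unity we can write $g(F)-F=\sum_mf_m(g)F_m(g)$. Here the sum is finite, the $f_m$ are smooth functions vanishing at~$e$, and the $F_m$ are smooth $\cat V$-valued functions. Each $f_mD$ has order~$-1$, so it is an $L^1$-function. Since $[U_g,F]=(g(F)-F)U_g$, we have on smooth vectors
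\[
[U(D),F]=\sum_m\int_G(f_mD)(g)\,F_m(g)\,U_g\,dg .
\]
Now approximate the $F_m$ uniformly on the support of~$D$ by step functions.
\end{proof}

\begin{Prop}\label{Prop:key}
Let $T$ and $B$ be as in \S\ref{subsec:j}, and let $z\in\Rep(G\times T)$. Suppose that $z\cdot[1]=\iota\circ y$ for some $y\in\KK^{G\times T}(\bbC,C^*G)$. Then $zx=0$ for every $x\in\KK^{G\times T}(\bbC,B)$ with $j(x)=0$.
\end{Prop}

\begin{proof}
Apply Lemma~\ref{Lem:comm} to a cycle $(\cat E,U,F)$ for~$x$, with $\cat V$ the compact operators. It shows that the same cycle defines a class $x^\Psi\in\KK^{G\times T}(\Psi,B)$. By construction $x^\Psi\circ[1]=x$ and $x^\Psi\circ\iota=x^\flat$. Hence $zx=x^\Psi\circ\iota\circ y=x^\flat\circ y$, which vanishes by~\eqref{eq:flat}.
\end{proof}

\section{The Kasparov ring of \texorpdfstring{$\SL_3$}{SL3}}

In this section $\bbF$ is $\bbR$ or~$\bbC$, and $G=\SL_3(\bbF)$. Let $p\in C^*G$ be the Kazhdan projection, which acts in every representation as the projection onto the invariant vectors. Our goal is the following result.

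\begin{Thm}\label{Thm:SL3}
For every separable C*-algebra $B$ with trivial action, the map $x\mapsto j(x)\circ[p]$ is an isomorphism
\[
(1-\gamma)\KK^G(\bbC,B)\overset{\sim}{\longrightarrow}K_0(B).
\]
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{Thm:A} and Corollary~\ref{Cor:tt} from Theorem~\ref{Thm:SL3}]
For $B=\bbC$ the map is the index on invariant vectors. This index vanishes on $\gamma\Rep(G)\subseteq\fr$, and so sends $1-\gamma$ to~$1$. Thus $(1-\gamma)\Rep(G)=\bbZ\cdot(1-\gamma)\cong\bbZ$, which gives Theorem~\ref{Thm:A}.

The idempotent $\gamma$ splits $\cat T^G$ as a product. By Recollection~\ref{Rec:gamma}(a), restriction is an equivalence from the first factor to~$\cat T^K$. The second factor is generated by the summand $\mathsf N$ of $\bbC$ cut out by $1-\gamma$. The tt-functor $B\mapsto\mathsf N\otimes B$ from $\Boot$ to this factor preserves countable coproducts. By Theorem~\ref{Thm:SL3} it is bijective on morphisms out of the generator~$\bbC$, so it is an equivalence. The localizing subcategories of $\Boot$ correspond to the subsets of $\Spec\bbZ$ by \cite{Del11}. Finally, the graded endomorphism ring of the unit of $\cat K^G$ is $(\Rep(K)\times\bbZ)[\beta^{\pm1}]$, with $\beta$ the Bott element. It is regular and noetherian, so the comparison map is a homeomorphism by \cite[Thm.\,1.1]{DS16}.
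\end{proof}

\subsection{The unitary dual}
Let $P$ be the stabilizer of a line in~$\bbF^3$, let $L\cong\GL_2(\bbF)$ be its Levi quotient, and let $X=G/P$ be the projective plane. Both $P$ and $L$ map to $\mathrm{PGL}_2(\bbC)$ with amenable kernel and closed image. Hence $\gamma_P=1$ and $\gamma_L=1$.

\begin{Rec}\label{Rec:dual}
The group $\GL_3(\bbF)$ is generated by $G$ and its centre, so the classification in \cite{Vog86,Tad09} gives the following. Each $\sigma\in\widehat L$ is a unitary principal series, or a discrete series (only for $\bbF=\bbR$), or it is non-tempered, that is, a character or a complementary series. Unitary induction from~$P$ preserves irreducibility and defines a continuous surjection
\[
\Ind\colon\widehat L\longrightarrow\widehat G\smallsetminus\{1\}.
\]
The representation $\Ind\sigma$ is tempered if and only if $\sigma$ is. Two distinct elements of $\widehat L$ have the same image precisely when both are principal series and the corresponding characters of the diagonal subgroup of~$G$ differ by a permutation.
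\end{Rec}

Induction is implemented by a full Hilbert $C^*L$-module~$\cat F$, on which $C(X)\rtimes G$ acts by compact operators. Since $X$ is compact, so does~$C^*G$.

\begin{Lem}\label{Lem:ideal}
Let $\Omega\subseteq\widehat G$ be open. Let $\Omega'$ be an open and closed subset of $\Ind^{-1}(\Omega)$ which maps bijectively to~$\Omega$. Then the action on $\cat F$ gives an isomorphism
\[
(C^*G)_\Omega\cong\bbK\big(\cat F\cdot(C^*L)_{\Omega'}\big).
\]
\end{Lem}

\begin{proof}
The ideal $(C^*G)_\Omega$ maps into the ideal of $\bbK(\cat F)$ which corresponds to $\Ind^{-1}(\Omega)$, and the right-hand side is a direct summand of that ideal. The map to this summand is injective, because every irreducible representation of $(C^*G)_\Omega$ factors through it. Irreducible representations of the summand remain irreducible on the image, and inequivalent ones remain inequivalent. The map is therefore onto, by the Stone--Weierstrass theorem for type~I algebras \cite[11.1.6]{Dix77}.
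\end{proof}

\begin{Cor}\label{Cor:ker}
The map $[p]\colon\bbC\to\ker\lambda$ is a KK-equivalence.
\end{Cor}

\begin{proof}
We have $\ker\lambda=\bbC p\oplus(C^*G)_\Omega$, where $\Omega$ consists of the nontrivial non-tempered representations. By Lemma~\ref{Lem:ideal}, the second summand is Morita equivalent to the kernel of $C^*L\to C^*_rL$. This kernel is zero in $\KK$ by Lemma~\ref{Lem:CK}, since $\gamma_L=1$.
\end{proof}

\subsection{Lifting the distinguished eigenline}
We identify $\fg^*$ with $\fg$ by the form $\re\tr(\xi Y)$. The points of $\bbS$ with non-amenable stabilizer are the diagonalizable matrices with eigenvalues $(-2b,b,b)$. A matrix near these has a distinguished eigenline. We will realize functions of this line by commuting multipliers of~$C^*G$.

\begin{Not}
Write $\det(t-\xi)=t^3+e_2(\xi)t-e_3(\xi)$. By the Harish-Chandra isomorphism there are central elements $Z_2,Z_3$ of the complexified enveloping algebra, with principal symbols $e_2,e_3$, which act by $e_2(\nu)$ and $e_3(\nu)$ in any representation of infinitesimal character~$i\nu$. For $\pi\in\widehat G$ we call the three zeros of $t^3+\pi(Z_2)t-\pi(Z_3)$ the \emph{parameters} of~$\pi$. As an unordered triple they depend continuously on~$\pi$.

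For $w\in\bbF^3$ and $\alpha\in(\bbF^3)^*$ let
\[
Y_{w,\alpha}=w\otimes\alpha-\tfrac13\alpha(w)\cdot1\ \in\fg .
\]
If $w$ lies in the line fixed by~$P$, then $Y_{w,\alpha}$ lies in the Lie algebra of~$P$, and its image in that of~$L$ is central. It acts in $\sigma\in\widehat L$ by the scalar
\begin{equation}\label{eq:a}
i\re\big(a(\sigma)\,\alpha(w)\big)
\end{equation}
for a unique continuous function $a\colon\widehat L\to\bbF$. By the formula for the infinitesimal character of an induced representation, $a(\sigma)$ is one of the parameters of $\Ind\sigma$. Call the other two $b_1(\sigma)$ and~$b_2(\sigma)$. For a discrete series these two are complex conjugates. For non-tempered~$\sigma$, we have $|b_1(\sigma)-b_2(\sigma)|\leq c$ with a constant~$c$ independent of~$\sigma$. We take $c$ larger than the moduli of the parameters of the trivial representation.
\end{Not}

If $a+b_1+b_2=0$ and $|b_1-b_2|<|a|$, then $|b_1|$ and $|b_2|$ are both less than~$|a|$. So an unordered triple with sum zero has at most one such entry~$a$, which we call \emph{distinguished}.

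\begin{Cons}
Let $\Omega\subseteq\widehat G$ be the open set of representations with a distinguished parameter of modulus greater than~$c$. Let $\Omega'$ be the set of $\sigma\in\Ind^{-1}(\Omega)$ for which this parameter is $a(\sigma)$. It is open and closed in $\Ind^{-1}(\Omega)$.

The map $\Omega'\to\Omega$ is bijective. Indeed, if $\Ind\sigma\in\Omega$ and $\sigma$ is a principal series, then by Recollection~\ref{Rec:dual} exactly one element of its fibre lies in~$\Omega'$. Otherwise the fibre is $\{\sigma\}$, and we must see that $b_1=b_1(\sigma)$, say, is not the distinguished parameter. For a discrete series this holds because $|b_1|=|b_2|$. For non-tempered~$\sigma$ it would give $|b_1+2b_2|<|b_1|$ and hence $|b_1|<c$, contrary to the definition of~$\Omega$.

By Lemma~\ref{Lem:ideal}, the action of $C(X)$ on $\cat F$ defines a unital equivariant homomorphism $C(X)\to M((C^*G)_\Omega)$. Choose a continuous function $\varphi\colon\widehat G\to[0,1]$ of the parameters which vanishes outside~$\Omega$ and equals~$1$ when
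\begin{equation}\label{eq:phi}
|b_1-b_2|\leq\tfrac12|a|\qquad\textrm{and}\qquad|a|\geq2c .
\end{equation}
By the Dauns--Hofmann theorem, $\varphi$ is a central multiplier of $C^*G$, and it maps $C^*G$ into $(C^*G)_\Omega$. Let $\mathrm cX=([0,1]\times X)/(\{0\}\times X)$ be the cone on~$X$, with first coordinate~$t$. We obtain a unital equivariant homomorphism
\[
\theta\colon C(\mathrm cX)\longrightarrow M(C^*G),\qquad f\otimes h\longmapsto f(\varphi)\,h\quad(f\in C_0(0,1],\ h\in C(X)).
\]
Let $\widetilde\Psi$ be the C*-algebra generated by $\Psi$ and the image of~$\theta$. By Lemma~\ref{Lem:comm} with $\cat E=C^*G$ and $\cat V=M(C^*G)$, the quotient $\widetilde\Psi/C^*G$ is commutative. Its spectrum is a closed invariant subset $\widetilde\bbS\subseteq\bbS\times\mathrm cX$ which projects onto~$\bbS$.
\end{Cons}

Let $W\subseteq\bbS$ be the invariant open set of matrices whose eigenvalues can be labelled $a,b_1,b_2$ so that $|b_1-b_2|<\frac12|a|$.

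\begin{Lem}\label{Lem:joint}
Let $(\xi,[t,\ell])\in\widetilde\bbS$ with $\xi\in W$. Then $t=1$, and $\ell$ is the eigenline of the distinguished eigenvalue~$a$ of~$\xi$. In particular $\widetilde\bbS\to\bbS$ is a homeomorphism over~$W$.
\end{Lem}

\begin{proof}
Let $\omega$ be the corresponding character of~$\widetilde\Psi$. The irreducible representations of~$G$ form a faithful family for $\widetilde\Psi$. By \cite[3.4.1]{Dix77}, $\omega$ is therefore the limit of a sequence of states given by unit vectors $v_k$ in representations $\pi_k\in\widehat G$. Since $\omega$ is multiplicative,
\begin{equation}\label{eq:eigen}
\|\pi_k(D)v_k-\omega(D)v_k\|\longrightarrow0\qquad(D\in\widetilde\Psi).
\end{equation}
Let $\Lambda=\Lambda_0^*\Lambda_0$, where $\Lambda_0$ is a pseudodifferential operator with principal symbol $|\cdot|^{-1/2}$. Thus $\Lambda$ is a positive element of $C^*G$ of order~$-1$. We apply \eqref{eq:eigen} to $\Lambda$, $Z_2\Lambda^2$ and $Z_3\Lambda^3$. It says that the function
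\[
h\longmapsto h^2+|\pi_k(Z_2)h^2-e_2(\xi)|^2+|\pi_k(Z_3)h^3-e_3(\xi)|^2
\]
has integral tending to zero against the spectral measure of $\pi_k(\Lambda)$ at~$v_k$. So there are numbers $h_k\geq0$ with
\[
h_k\to0,\qquad h_k^2\pi_k(Z_2)\to e_2(\xi),\qquad h_k^3\pi_k(Z_3)\to e_3(\xi).
\]
On $W$ we have $e_3(\xi)\neq0$. Hence $h_k>0$ for large~$k$, and $h_k^{-3}\pi_k(\Lambda)^3v_k-v_k\to0$. Since $|s-1|\leq|s^3-1|$ for $s\geq0$, this implies
\begin{equation}\label{eq:h}
h_k^{-1}\pi_k(\Lambda)v_k-v_k\longrightarrow0 .
\end{equation}
Moreover, the parameters of $\pi_k$ multiplied by $h_k$ converge to the eigenvalues of~$\xi$. For large~$k$ they therefore satisfy~\eqref{eq:phi}. It follows that $t=\lim\varphi(\pi_k)=1$, that $\pi_k=\Ind\sigma_k$ with $\sigma_k\in\Omega'$, and that $h_ka(\sigma_k)\to a$.

Choose a smooth section $w$ of the tautological line bundle on~$X$ with $w(\ell)\neq0$, and fix $\alpha\in(\bbF^3)^*$. In a real basis $(Y_m)$ of $\fg$, write $Y_{w(\ell'),\alpha}=\sum_my_m(\ell')Y_m$ with smooth functions $y_m$ on~$X$. The element $Y_{w(\ell'),\alpha}$ lies in the Lie algebra of the stabilizer of~$\ell'$. By~\eqref{eq:a}, the operator $\sum_my_m\pi_k(Y_m)$ on the smooth sections defining $\Ind\sigma_k$ is thus multiplication by the function
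\[
i\re\big(a(\sigma_k)\,\alpha(w)\big)+\rho .
\]
Here $\rho$ is a smooth function, independent of~$k$, which comes from the half-densities. Consider $D=\sum_m\theta(t\,y_m)\,Y_m\Lambda\in\widetilde\Psi$. For large~$k$ we have
\[
\pi_k(D)v_k=\Big(i\re\big(h_ka(\sigma_k)\,\alpha(w)\big)+h_k\rho\Big)\,h_k^{-1}\pi_k(\Lambda)v_k .
\]
By \eqref{eq:eigen} and~\eqref{eq:h}, it follows that $\omega(D)=i\re\big(a\,\alpha(w(\ell))\big)$. Computing with symbols instead, we get
\[
\omega(D)=i\re\tr(\xi\,Y_{w(\ell),\alpha})=i\re\alpha(\xi\,w(\ell)).
\]
As $\alpha$ is arbitrary, $\xi\,w(\ell)=a\,w(\ell)$.
\end{proof}

\begin{Lem}\label{Lem:amen}
The action of $G$ on the compact space $\bbS\smallsetminus W$ is amenable.
\end{Lem}

\begin{proof}
A matrix $\xi$ outside $W$ is nilpotent or has three distinct eigenvalues. In the first case it determines a full flag in~$\bbC^3$, namely $\mathrm{im}\,\xi^2\subset\mathrm{im}\,\xi$ if $\xi^2\neq0$ and $\mathrm{im}\,\xi\subset\ker\xi$ if $\xi^2=0$. In the second case take the uniform measure on its six invariant flags. This is an equivariant Borel map from $\bbS\smallsetminus W$ to the probability measures on the complex flag variety. The action on that variety is amenable, and integrating its approximate invariant means shows that $\bbS\smallsetminus W$ is Borel amenable. By \cite{Ren15} it is topologically amenable.
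\end{proof}

\begin{Prop}\label{Prop:lift}
There is a class $y\in\KK^G(\bbC,C^*G)$ with $\iota\circ y=(1-\gamma)[1]$.
\end{Prop}

\begin{proof}
Write $H(A)=(1-\gamma)\KK^G(\bbC,A)$. Evaluation $C(\mathrm cX)\to C(X)$ at $t=1$ has the equivariant completely positive section $h\mapsto t\,h$. Moreover $H(C(X))=0$, because $\gamma_P=1$. Hence $1-\gamma$ times the unit of $C(\mathrm cX)$ comes from the ideal of functions vanishing at $t=1$.

The homomorphism $\theta$ sends this ideal into the preimage $A\subseteq\widetilde\Psi$ of $C_0(U)$, where $U=\{t<1\}\subseteq\widetilde\bbS$. By Lemma~\ref{Lem:joint}, $U$ is contained in the preimage $\widetilde Y$ of $\bbS\smallsetminus W$. This preimage is an amenable compact $G$-space by Lemma~\ref{Lem:amen}. So $H(C^*G)\to H(A)$ is bijective by Proposition~\ref{Prop:exc}(a). We obtain $y\in H(C^*G)$ whose image in $H(\widetilde\Psi)$ is $1-\gamma$ times the unit.

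It remains to see that $H(\Psi)\to H(\widetilde\Psi)$ is injective. Let $\Psi_W\subseteq\Psi$ be the preimage of $C_0(W)$. By Lemma~\ref{Lem:joint} it is also an ideal of~$\widetilde\Psi$. The two quotients are $C(\bbS\smallsetminus W)$ and $C(\widetilde Y)$. By Proposition~\ref{Prop:exc}(a) again, $H(\Psi_W)$ maps bijectively to both $H(\Psi)$ and $H(\widetilde\Psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:SL3}]
For $b\in K_0(B)$ the class $(1-\gamma)b$ maps to~$b$, because $\gamma$ has a cycle without invariant vectors. This proves surjectivity. Now let $x=(1-\gamma)x$ satisfy $j(x)\circ[p]=0$. By \eqref{eq:j} and Lemma~\ref{Lem:CK}, the class $j(x)$ is determined by its restriction to $\ker\lambda$. This restriction is zero by Corollary~\ref{Cor:ker}, so $j(x)=0$. Propositions \ref{Prop:lift} and~\ref{Prop:key} then give $x=(1-\gamma)x=0$.
\end{proof}

\section{The spectrum for semisimple groups}\label{sec:spec}

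In this section we prove Theorem~\ref{Thm:B}. We need one preliminary step, which is a weak form of Kasparov's hypothesis that the tempered Fredholm representations form a ring isomorphic to~$\Rep(K)$ (see the discussion in \cite{JN21}).

\subsection{Induction over the stabilizers}

\begin{Lem}\label{Lem:strata}
Let $G$ be a reductive group with semisimple Lie algebra. There are closed invariant subsets $\bbS=Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_d=\emptyset$ such that each $Y_k\smallsetminus Y_{k+1}$ is a finite disjoint union of $G$-spaces with continuous equivariant maps to spaces $G/H$. Each such $H$ is a proper parabolic subgroup or the centralizer of a nonzero elliptic element of~$\fg$.
\end{Lem}

\begin{proof}
Identify $\fg^*$ with $\fg$. Let $\xi=\xi_e+\xi_h+\xi_n$ be the decomposition of $\xi\neq0$ into commuting elliptic, hyperbolic and nilpotent parts. We define a proper parabolic subalgebra $\mathfrak q(\xi)\subset\fg_\bbC$ as follows.
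\begin{itemize}
\item If $\xi_h\neq0$, take the sum of the nonnegative eigenspaces of $\mathrm{ad}\,\xi_h$.
\item If $\xi_h=0$ and $\xi_n\neq0$, take the Jacobson--Morozov parabolic of~$\xi_n$.
\item If $\xi=\xi_e$, take the sum of the nonnegative eigenspaces of $i\,\mathrm{ad}\,\xi$.
\end{itemize}
In the first two cases $\mathfrak q(\xi)$ is defined over~$\bbR$, and its normalizer in~$G$ is a proper parabolic subgroup. In the third case its normalizer is the centralizer of~$\xi$. Only finitely many $G$-orbits of subalgebras occur. For the third case, this is because every elliptic element is conjugate into the Lie algebra of a fixed maximal torus of~$K$.

The map $\mathfrak q$, from $\bbS$ to a union of Grassmannians, is equivariant and semialgebraic. The orbits are semialgebraic and locally closed. Given a nonempty closed invariant semialgebraic set~$Y_k$, remove from it all points having a neighbourhood in $Y_k$ which $\mathfrak q$ maps continuously into a single orbit. Call the result~$Y_{k+1}$. It is closed, invariant and semialgebraic, and it has smaller dimension by the cell decomposition theorem. So the process stops.
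\end{proof}

\begin{Prop}\label{Prop:reg}
For every reductive group~$G$, the ideal $\fm_G=(1-\gamma)\fr_G$ of $\Rep(G)$ is nilpotent.
\end{Prop}

\begin{proof}
We use induction on $\dim[\fg,\fg]$. If this is zero, then $G$ is amenable and $\gamma=1$.

Write $G={}^0G\times\bbR^d$, where ${}^0G$ has compact centre. Let $T$ be the identity component of this centre, and let $G'$ be the connected subgroup with Lie algebra $[\fg,\fg]$. The compact Lie group ${}^0G/G'$ has a finite subgroup meeting every component. Let $M$ be its preimage in~${}^0G$. Then $M\times T\to{}^0G$ is surjective with finite kernel. Pulling back along it is injective on Kasparov rings, as one sees by taking invariants under the kernel. By Lemma~\ref{Lem:contract}, the map $\Rep(G)\to\Rep(M\times T)$ is injective as well, and it sends $\fm_G$ into $\fm_{M\times T}$. We may therefore assume that $G=M\times T$, where $M$ has semisimple Lie algebra.

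Consider the extension \eqref{eq:psi} for~$M$, with $T$ acting trivially, and put $\fm=\fm_G$. Let $H\leq M$ be one of the subgroups in Lemma~\ref{Lem:strata}. Some power of $\fm$ restricts to zero on $H\times T$. If $H$ is a centralizer, this is the induction hypothesis. If $H$ is parabolic, it follows from the induction hypothesis for its Levi subgroup and Lemma~\ref{Lem:contract}. Hence a power of $\fm$ annihilates each $C_0(Y_k\smallsetminus Y_{k+1})$.

Since $\fm\subseteq\fr$, Proposition~\ref{Prop:exc}(b) and \eqref{eq:ann} show by descending induction on~$k$ that a power of $\fm$ annihilates $C(Y_k)$. In particular this holds for $C(\bbS)$. By Proposition~\ref{Prop:exc}(b) once more, some power $\fm^n$ annihilates $\cone(\iota)$. So $z\cdot[1]$ factors through~$\iota$ for every $z\in\fm^n$.

If $x$ is regular, then $j(x)$ factors through $C^*_rM$. Hence $j((1-\gamma)x)=0$ by \eqref{eq:j} and Lemma~\ref{Lem:CK}. Proposition~\ref{Prop:key} now gives $\fm^{n+1}=0$.
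\end{proof}

\subsection{Invariant vectors}
From now on $G$, $G_i$, $N_J$ and $K_J$ are as in Theorem~\ref{Thm:B}. The Kazhdan projection $p_i\in C^*G_i$ is a central multiplier of $C^*G$. It commutes up to compact operators with the operator of any cycle or homotopy. These projections therefore split the additive group of $\Rep(G)$ as
\[
\Rep(G)=\bigoplus_{J\subseteq\{1,\ldots,r\}}\Rep_J .
\]
Here $\Rep_J$ consists of the classes of cycles on which $G_i$ acts trivially for $i\in J$ and without invariant vectors for $i\notin J$. Inflation identifies $\Rep(G/N_J)$ with $\bigoplus_{J'\supseteq J}\Rep_{J'}$.

The group $G_i$ has no nontrivial finite-dimensional unitary representations. So if a representation of $G_i$ has no invariant vectors, neither has its tensor product with any other. It follows that
\begin{equation}\label{eq:mult}
\Rep_J\cdot\Rep_{J'}\subseteq\Rep_{J\cap J'} .
\end{equation}
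In particular the projection $\Rep(G)\to\Rep(G/N_J)$ is a ring homomorphism, and so is~$\Phi_J$. Let $\gamma_J\in\Rep_J$ be the inflation of the element $\gamma$ of $G/N_J$.

\begin{Lem}\label{Lem:nil}
There is an $n$ such that every product of $n$ elements of $\fn_J=(1-\gamma_J)\Rep_J$ is zero.
\end{Lem}

\begin{proof}
Replacing $G$ by $G/N_J$, we may assume that $J=\emptyset$. Let $N=G_1\cdots G_r$, and let $H\leq G$ be the preimage of a maximal compact subgroup of $G/N$. It is a reductive group, the product of $N$ and a compact group commuting with~$N$. Since $\gamma_{G/N}=1$, the unit of $\KK^G$ is a retract of an algebra induced from~$H$. So restriction $\Rep(G)\to\Rep(H)$ is injective. By Proposition~\ref{Prop:reg} it suffices to find an~$m$ such that all products of $m$ elements of $\Rep_\emptyset$ are regular on~$H$.

By Cowling's theorem \cite{Cow79}, there is an integer $k$ such that every nontrivial irreducible unitary representation of any $G_i$ has a dense set of vectors with coefficients in $L^{2k}$. A tensor product of $k$ such representations is tempered. By taking direct integrals, the same holds for a tensor product of $k$ representations of $G_i$ without invariant vectors. The algebras $C^*_rG_i$ are nuclear, so a representation which is tempered on every $G_i$ is tempered on~$N$.

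By \cite{CHH88}, the coefficients of vectors finite under a maximal compact subgroup in a tempered representation of~$N$ are bounded by multiples of Harish-Chandra's function~$\Xi$. Since $\Xi^2\in L^2N$, a tensor product of two representations of~$H$ that are tempered on~$N$ has a total set of vectors with coefficients in $L^2H$. It is then contained in a multiple of $L^2H$ by \cite[13.8.6]{Dix77}. A Kasparov product is represented on the tensor product of the representations, so $m=2k$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
We have $\Rep(G)=\bigoplus_J\gamma_J\Rep_J\oplus\bigoplus_J\fn_J$. Since the ring is commutative, the $\fn_J$ generate a nilpotent ideal by Lemma~\ref{Lem:nil}. Each $K_J$ is connected, so each $\Rep(K_J)$ is a noetherian domain, and $\Phi$ vanishes on this ideal.

By \eqref{eq:mult} we have $\gamma_J\Rep_J=\gamma_J\Rep(G/N_J)$. By Recollection~\ref{Rec:gamma}(a), $\Phi_J$ maps this group bijectively to $\Rep(K_J)$. Moreover, $\Phi_J$ vanishes on $\Rep_{J'}$ unless $J\subseteq J'$. The restriction of $\Phi$ to $\bigoplus_J\gamma_J\Rep_J$ is thus triangular with invertible diagonal entries, hence bijective. So $\Phi$ is onto, and its kernel is $\bigoplus_J\fn_J$.
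\end{proof}

\section{Nilpotent elements in real rank one}\label{sec:nil}

Let $G$ be a connected simple Lie group of real rank one, with finite centre and property~(T). Let $\cat I$ be the set of non-tempered isolated points of~$\widehat G$. Each $\sigma\in\cat I$ defines a direct summand $\bbK(\cat H_\sigma)$ of $C^*G$. Choose a minimal projection $p_\sigma$ in it, and put
\[
m_\sigma(x)=j(x)\circ[p_\sigma]\in\bbZ\qquad(x\in\Rep(G)).
\]
The trivial representation $1$ lies in~$\cat I$. By Theorem~\ref{Thm:B}, the nilradical $\fn$ of $\Rep(G)$ is the kernel of $m_1$ on $(1-\gamma)\Rep(G)$.

\begin{Prop}\label{Prop:isolated}
For each nontrivial $\pi\in\cat I$ there is an element $x_\pi\in\fn$ with $m_\pi(x_\pi)=1$ and $m_\sigma(x_\pi)=0$ for all other $\sigma\in\cat I$.
\end{Prop}

\begin{proof}
Applying $\pi$ to \eqref{eq:psi} gives an extension
\[
0\longrightarrow\bbK(\cat H_\pi)\longrightarrow\pi(\Psi)\longrightarrow C(Y)\longrightarrow0
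\]
with $Y\subseteq\bbS$ closed and invariant. Let $f$ be an invariant polynomial, homogeneous of degree $d>0$. It is the symbol of a central element $Z$ of the enveloping algebra. If $D$ has symbol $|\cdot|^{-d}$, then $\pi(ZD)$ is a scalar multiple of the compact operator $\pi(D)$. So $f$ vanishes on~$Y$, and $Y$ consists of nilpotent elements.

Let $P$ be a minimal parabolic subgroup. In real rank one, a nonzero nilpotent element lies in the nilradical of exactly one minimal parabolic subalgebra. This defines an equivariant map $Y\to G/P$, which is continuous because its graph is closed. Hence $Y$ is amenable. By Proposition~\ref{Prop:exc}(a), there is a class $y\in(1-\gamma)\KK^G(\bbC,\bbK(\cat H_\pi))$ whose image in $\pi(\Psi)$ is $1-\gamma$ times the unit. Let $x_\pi\in(1-\gamma)\Rep(G)$ be its image under the Morita equivalence given by~$\cat H_\pi$.

The covariant representation on $\cat H_\pi$ defines a homomorphism $\kappa\colon\pi(\Psi)\rtimes G\to\bbK(\cat H_\pi)$. The class $j(x_\pi)$ is the composite of $y\rtimes G$ with the restriction of~$\kappa$ to $\bbK(\cat H_\pi)\rtimes G$. By the choice of~$y$, it equals $[\pi]\circ((1-\gamma)\rtimes G)$. For $\sigma\in\cat I$ we have $p_\sigma\in\ker\lambda$, so $(1-\gamma)\rtimes G$ fixes $[p_\sigma]$ by Lemma~\ref{Lem:CK}. Therefore $m_\sigma(x_\pi)$ is the rank of $\pi(p_\sigma)$. Taking $\sigma=1$ shows that $x_\pi\in\fn$.
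\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
Each of these groups has a $\theta$-stable parabolic subalgebra~$\mathfrak q$ whose Levi subgroup is locally the product of a compact torus and $\Sp(2,1)$. The corresponding unitary representations $A_{\mathfrak q}(\mu)$ of Vogan and Zuckerman \cite{VZ84} are non-tempered, because $\Sp(2,1)$ is not compact. By \cite[Thm.\,A.10]{Vog07}, $A_{\mathfrak q}(\mu)$ is isolated in $\widehat G$ if $\mu$ is sufficiently dominant, the Levi subgroup has compact centre, and its simple factors are non-compact with property~(T). These conditions hold for infinitely many infinitesimal characters, so $\cat I$ is infinite. By Proposition~\ref{Prop:isolated}, $\fn$ has infinite rank.

Suppose that $\Rep(G)$ is noetherian. Since $(1-\gamma)\Rep(G)/\fn\cong\bbZ$, each $\fn^k/\fn^{k+1}$ is then a finitely generated abelian group. As $\fn$ is nilpotent, it has finite rank, which is a contradiction.
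\end{proof}

\appendix
\section{Excision without equivariant sections}\label{sec:app}

In this Appendix we prove Proposition~\ref{Prop:exc}. For a $G$-algebra~$D$, the Hilbert module $L^2(G,D)$ carries the action $(g\eta)(t)=g(\eta(g^{-1}t))$. A sequence $\eta_k\in L^2(G,D)^{m}$ is \emph{almost invariant} if $\|\eta_k\|\leq1$ and $\|g\eta_k-\eta_k\|\to0$ uniformly on compact subsets of~$G$. A compact metrizable $G$-space $Y$ is amenable precisely when there is an almost invariant sequence in $C_c(G,C(Y))$ with $\langle\eta_k,\eta_k\rangle=1$.

We will use Kasparov's lemma \cite[\S1.4]{Kas88}: an invariant ideal in a separable $G$-algebra has an approximate unit which is quasi-central and asymptotically invariant, uniformly on compact subsets of~$G$.

\begin{Lem}\label{Lem:section}
Let $I\subseteq A\subseteq D$ be separable $G$-algebras, with $I$ an ideal of~$D$. Suppose that $A\to Q=A/I$ has a completely positive contractive section~$s$, not necessarily equivariant. Suppose also that there is an almost invariant sequence $\eta_k\in L^2(G,D/I)^m$ with $\langle\eta_k,q\eta_k\rangle\to q$ for all $q\in Q$. Then
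\[
A\otimes\bbK(L^2G)\longrightarrow Q\otimes\bbK(L^2G)
\]
has an equivariant completely positive contractive section.
\end{Lem}

\begin{proof}
For $q\in Q$ let $\tilde s(q)$ act on $L^2(G,D)^m$ as multiplication by $t\mapsto t(s(t^{-1}q))$. The map $\tilde s$ is completely positive, contractive and equivariant, and $\tilde s(q)$ reduces to~$q$ modulo~$I$.

Fix a dense sequence $(q_i)$ in~$Q$ and an increasing sequence of compact sets $C_k$ whose interiors cover~$G$. Lift each $\eta_k$ to a contraction in $L^2(G,D)^m$, denoted by the same letter. Let $(u_k)$ be an increasing approximate unit of~$I$ as in Kasparov's lemma, and put $d_k=(u_{k+1}-u_k)^{1/2}$. Passing first to a subsequence of $(\eta_k)$ and then to one of $(u_k)$, we can arrange that the four elements
\[
(g\eta_k-\eta_k)d_k,\qquad g(d_k)-d_k,\qquad\big(\langle\eta_k,\tilde s(q_i)\eta_k\rangle-s(q_i)\big)d_k,\qquad[d_k,s(q_i)]
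\]
have norm at most $2^{-k}$ for all $g\in C_k$ and $i\leq k$.

Let $\cat E=\bigoplus_kL^2(G,I)^m$. The sum $\sum d_k^2=1-u_1$ converges strictly, so $V=(\eta_kd_k)_k$ is an adjointable contraction $I\to\cat E$. By the first two estimates, $g\mapsto g(V)-V$ is norm continuous with values in the compact operators. By the last two,
\begin{equation}\label{eq:V}
V^*\tilde s(q)V-s(q)\in I\qquad(q\in Q),
\end{equation}
where both terms are read in $M(I)$.

Define $\widetilde V\colon L^2(G,I)\to L^2(G,\cat E)$ by $(\widetilde Vf)(g)=g(V)f(g)$. This contraction is equivariant. Hence
\[
S=\widetilde V^*(\tilde s\otimes\id)(\,\cdot\,)\widetilde V\colon Q\otimes\bbK(L^2G)\longrightarrow M(I\otimes\bbK(L^2G))
\]
is completely positive, contractive and equivariant. For $b\in\bbK(L^2G)$ the operator $(1\otimes b)(\widetilde V-V\otimes1)$ is compact, because $g(V)-V$ is compact and depends continuously on~$g$. Writing $b$ as a product of two compact operators and using~\eqref{eq:V}, we get
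\[
S(q\otimes b)-s(q)\otimes b\in I\otimes\bbK(L^2G).
\]
So $S$ lifts the Busby invariant of the stabilized extension, and defines the required section.
\end{proof}

\begin{Lem}\label{Lem:pair}
Let $G$ be reductive and let $x\in\Rep(G)$ be regular. Then $x$ factors through the unit $\bbC\to B$ of a separable unital $G$-algebra~$B$ which has an almost invariant sequence $\eta_k\in L^2(G,B)^2$ with $\langle\eta_k,\eta_k\rangle\to1$.
\end{Lem}

\begin{proof}
After adding a degenerate cycle, $x$ is represented on $\cat H=\cat H_+\oplus\cat H_-$, where both summands are multiples of $L^2G$. We take the operator $F$ to be an odd self-adjoint contraction. Let $B_0$ be the algebra of even $G$-continuous operators which commute with~$F$ up to compact operators, and let $I_0$ be its ideal of even compact operators. For every separable unital invariant subalgebra $B\subseteq B_0$, the pair $(\cat H,F)$ defines a class in $\KK^G(B,\bbC)$ which restricts to~$x$. It therefore suffices to find the sequence in $L^2(G,B_0)^2$.

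Let $P$ be a minimal parabolic subgroup. Then $G/P$ is a compact amenable $G$-space, and $C(G/P)$ acts covariantly on $\cat H_\pm$ by multiplication. Choose an almost invariant sequence $\zeta_k\in C_c(G,C(G/P))$ with $\langle\zeta_k,\zeta_k\rangle=1$. The completely positive contraction
\[
C(G/P)\longrightarrow B_0,\qquad f\longmapsto f|_{\cat H_+}\oplus(FfF)|_{\cat H_-}
\]
is a unital equivariant homomorphism modulo~$I_0$. Let $\zeta_k'$ be the image of~$\zeta_k$. For a positive contraction $u\in I_0$, put
\[
\eta_k=\big(\zeta'_k(1-u^2)^{1/2},\ \zeta_ku\big)\in L^2(G,B_0)^2 ,
\]
where in the second entry $\zeta_k$ acts on all of $\cat H$ by multiplication. Then $\|\eta_k\|\leq1$. Let $u$ run through an asymptotically invariant approximate unit of~$I_0$. Since $\langle\zeta_k',\zeta_k'\rangle-1\in I_0$, the inner product $\langle\eta_k,\eta_k\rangle$ tends to~$1$. The upper limit of $\|g\eta_k-\eta_k\|$ is at most $2\|g\zeta_k-\zeta_k\|$, uniformly on compact sets. Choosing $u$ far enough out for each~$k$ gives the result.
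\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:exc}]
For an extension $\mathfrak e\colon I\to A\to Q$ of $G$-algebras, let $Z(\mathfrak e)$ be the mapping cone algebra of the canonical homomorphism from $I$ to the mapping cone of $A\to Q$. This is functorial for morphisms of extensions. By the octahedral axiom, $\cone(I\to A)$ is an extension of $Q$ by a suspension of $Z(\mathfrak e)$ in $\KK^G$. If $\mathfrak e$ has an equivariant completely positive contractive section, then $Z(\mathfrak e)\cong0$ \cite[\S2.3]{MN06}. By Morita invariance the same holds under the hypotheses of Lemma~\ref{Lem:section}. In our case $Q=C_0(U)$ is nuclear, so $\mathfrak e$ has a non-equivariant section by the Choi--Effros theorem.

(a) Let $U$ be open in the amenable compact space~$Y$. Multiply an almost invariant sequence for $Y$ by an asymptotically invariant approximate unit of $C_0(U)$. The result satisfies the hypothesis of Lemma~\ref{Lem:section} with $D=A$. Hence $\cone(I\to A)\cong C_0(U)$, and we conclude by Recollection~\ref{Rec:gamma}(d).

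(b) By \eqref{eq:ann} it suffices to show that every regular $x$ annihilates $Z(\mathfrak e)$. Let $B$ be as in Lemma~\ref{Lem:pair}, and consider the extension
\[
\mathfrak e'\colon\quad I\otimes B\longrightarrow A\otimes1+I\otimes B\longrightarrow Q .
\]
It satisfies the hypotheses of Lemma~\ref{Lem:section} with $D=A^+\otimes B$, where $A^+$ is the unitization, because $B$ commutes with~$Q$. Thus $Z(\mathfrak e')\cong0$. The unit of~$B$ induces a morphism $\mathfrak e\to\mathfrak e\otimes B$ which factors through~$\mathfrak e'$. So the map $Z(\mathfrak e)\to Z(\mathfrak e\otimes B)=Z(\mathfrak e)\otimes B$ is zero in $\KK^G$. Multiplication by $x$ on $Z(\mathfrak e)$ factors through this map, and therefore vanishes.
\end{proof}

\end{document}
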